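\documentclass{amsart}
\usepackage{amssymb}

\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\tr}{tr}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\der}{\mathrm{der}}
\newcommand{\ssc}{\mathrm{sc}}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cE}{\mathcal E}
\newcommand{\cP}{\mathcal P}
\newcommand{\g}{\hat{\mathfrak g}}

\numberwithin{equation}{subsection}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{intro}{Theorem}
\renewcommand{\theintro}{\Alph{intro}}

\begin{document}

\title[Twisted endoscopic transfer and Euler products]
{On twisted endoscopic transfer of automorphic representations and the continuation of Euler products}
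\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Satake parameters of an automorphic representation, transferred along any twisted endoscopic embedding, are automorphic either on the target group or on one of its iterated endoscopic groups with $\theta=1$. No local hypothesis is made. This suffices for the meromorphic continuation of several Euler products outside Langlands's list. Among them are the spinor $L$-functions of all automorphic representations of $GSp(8)$, $GSp(10)$ and $GSp(12)$, and the $L$-functions of degree $26$ of all automorphic representations of $F_4$.
\end{abstract}

\maketitle

\section{Introduction}

Twisted endoscopy is meant to produce cases of functoriality. Let $G$ be a quasi-split connected reductive group over a number field $k$. Let $\theta$ be an automorphism of finite order preserving a $k$-splitting, and let $(H,\cH,s,\xi)$ be endoscopic data for $(G,\theta,\mathbf a)$ in the sense of \cite{KS}. The embedding $\xi$ carries the Satake parameters of an automorphic representation of $H$ to a family $c$ of conjugacy classes in ${}^LG$. One expects $c$ to be automorphic.

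The main tool for this problem is now available. Using the transfer factors of \cite{KS} as corrected in \cite{KS12}, M\oe glin and Waldspurger \cite{MW} stabilized the twisted trace formula, subject to the twisted weighted fundamental lemma. Halleck-Dub\'e \cite{HD} has recently supplied that lemma. We rely on both works.

Stabilization does not by itself give the transfer. It writes the $c$-part of the twisted trace formula as a sum of stable terms, and these terms may cancel. They do cancel, already when $\theta=1$, for certain Saito--Kurokawa parameters with root number $-1$. Transfer has been obtained for particular targets, notably $GL(N)$ \cite{AC,A13,Shin}, the classical groups and their similitude groups \cite{A13,Xu}, and $D_4$ with triality \cite{CG,Gan}. For general groups, Labesse \cite{Lab} proved cyclic base change under the assumption of Steinberg components. Our first result applies to all data and all representations.

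\begin{intro}\label{thm.A}
Let $\pi$ be an automorphic representation of an inner form of $H$, and let $c$ be the resulting family in ${}^LG$. Then at least one of the following holds.
\begin{enumerate}
\item The family $c$ is, at almost all places, the family of Satake parameters of an automorphic representation of $G$.
\item There is a chain $G=G_0,G_1,\dots,G_n$ with $n\ge1$, in which each $G_{i+1}$ is a proper endoscopic group of $G_i$ with $\theta=1$ and arbitrary $\mathbf a$, such that $c$ comes from an automorphic representation of $G_n$.
\end{enumerate}
\end{intro}

As usual, $H$ and the $G_i$ are replaced by $z$-extensions where necessary. The theorem reduces weak functoriality for twisted endoscopy to the case $\theta=1$. It includes base change for every reductive group and every solvable Galois extension. We do not prove that (2) implies (1), so the transfer to $G$ itself remains open for endoscopic $c$. For the continuation of Euler products, however, (2) turns out to be as useful as (1).

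\begin{intro}\label{thm.B}
The partial $L$-function $L^S(s,\pi,r)$ continues meromorphically to $\mathbb C$ for every automorphic representation $\pi$ of every inner form of the following groups over $k$:
\begin{enumerate}
\item $GSp(2n)$ for $n=4,5,6$, with $r$ the spin representation of degree $2^n$;
\item $GSp(2a)\times GSp(2b)$ for $4\le a+b\le6$, with $r$ the tensor product of the two spin representations;
\item $F_4$, with $r$ of degree $26$, and $F_4\times GL(2)$, with $r$ of degree $26\cdot2$;
\item the adjoint groups of outer type $E_6$, with $r$ of degree $54$, induced from the representation of degree $27$.
\end{enumerate}
\end{intro}

In particular the spinor zeta function of any Siegel eigenform of genus $4$, $5$ or $6$ is meromorphic. Genus $2$ is due to Andrianov \cite{And}, and genus $3$ follows from Langlands's theory of Euler products \cite{L71,AS}. For globally generic $\pi$ there are integral representations for $GSp(8)$ and $GSp(10)$ \cite{BG} and for $F_4$ \cite{GR}. We know of no earlier proof of Theorem \ref{thm.B} for arbitrary $\pi$. Our method gives neither a functional equation nor the location of the poles.

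The proof of Theorem \ref{thm.A} combines an induction with a positivity argument. For twisted $GL(N)$ this plan is Shin's \cite{Shin}, and the positivity is Arthur's \cite[Proposition 3.5.1]{A13}. Two further points are needed in general. First, an endoscopic group of a twisted endoscopic group must be placed inside a proper untwisted endoscopic group of $G$. Second, the transfers from different data must be shown to enter with the same sign. The second point rests on the corrected factor $\Delta'_0$ of \cite{KS12}.

In section \ref{sec.2} we set up the class of families that occurs in Theorem \ref{thm.A}. Section \ref{sec.3} shows that positive stable distributions cannot cancel under transfer. Theorem \ref{thm.A} is proved in section \ref{sec.4}, and Theorem \ref{thm.B} in section \ref{sec.5}. An appendix contains a short computation with outer automorphisms.

\section{Families of Satake parameters}\label{sec.2}

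\subsection{Automorphic families}
Let $W=W_k$ be the Weil group and $\Gamma$ the absolute Galois group. An \emph{$L$-extension} is a split extension
\[
1\to\hat G\to\cG\to W\to1
\]
of topological groups, where $\hat G$ is a connected complex reductive group and $W$ acts on its based root datum through a finite Galois group. It determines a quasi-split $k$-group $G$. For a finite extension $K/k$ we write $\cG_K$ for the preimage of $W_K$.

A \emph{family} in $\cG$ is a choice, for almost all places $v$, of a semisimple $\hat G$-conjugacy class $c_v$ over the Frobenius element, taken modulo inertia. Families that agree almost everywhere are identified.

By \cite[2.2]{KS} there are a $z$-extension $G_1$ of $G$ and an embedding $\xi_1:\cG\to{}^LG_1$. We call $c$ \emph{automorphic} if $\xi_1(c)$ is the family of Satake parameters of an automorphic representation of $G_1(\mathbb A)$. This does not depend on the $z$-pair $(G_1,\xi_1)$. Indeed, on the fiber product of two $z$-extensions the two embeddings differ by a central cocycle, which defines an automorphic character. By \cite{L79a}, an automorphic family is either cuspidal or the image of an automorphic family in a proper Levi subgroup.

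\subsection{Definition of $\cE(\cG)$}\label{sub.E}
Let $\tau$ be an automorphism of $\cG$ that induces the identity on $W$, preserves a Borel pair of $\hat G$, and has finite order in $\Out(\hat G)$. An $L$-extension $\cH\subset\cG$ is a \emph{twisted endoscopic subgroup} for $\tau$ if $\tau$ fixes it pointwise and $\hat H=(\hat G^\tau)^0$.

Suppose that $\cG={}^LG$. Then $\tau$ is the composite of $\Int(s)\circ{}^L\theta$ with multiplication by a cocycle of $W$ in $Z(\hat G)$, where $\theta$ preserves a splitting. So the twisted endoscopic subgroups of ${}^LG$ are exactly the groups $\xi(\cH)$ of \cite{KS}, for varying $\theta$ and $\mathbf a$.

If $\tau$ is inner on $\hat G$, we call $\cH$ an \emph{endoscopic subgroup}. Equivalently, $\hat H$ is the connected centralizer of a semisimple element $x\in\hat G_\ad$ that is fixed by $\cH$. The subgroup is proper when $x\ne1$. Levi subgroups are endoscopic, as are the groups of standard endoscopy.

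We define a set $\cE(\cG)$ by induction on the number of roots. A family in $\cG$ is \emph{imprimitive} if it is the image of a member of $\cE(\cH)$ for some proper endoscopic subgroup $\cH$. The set $\cE(\cG)$ consists of the families that are automorphic or imprimitive. The conclusion of Theorem \ref{thm.A} says that $c\in\cE({}^LG)$.

A homomorphism $\varphi:\cG\to\cG'$ over $W$ is called \emph{normal} if $\varphi(\hat G)\supset\hat G'_\der$.

\begin{lemma}\label{lem.formal}\hfill
\begin{enumerate}
\item A normal homomorphism $\varphi$ preserves automorphic families and maps $\cE(\cG)$ into $\cE(\cG')$.
\item Let $\hat G\subset\hat G_1$ be dual to a central extension by an induced torus, and let $\cG_1=\cG Z(\hat G_1)$. A family in $\cG$ lies in $\cE(\cG)$ if and only if it lies in $\cE(\cG_1)$.
\item For $G_0$ over a finite extension $K$ of $k$, Shapiro's lemma identifies the sets $\cE({}^L\Res_{K/k}G_0)$ and $\cE({}^LG_0)$.
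\end{enumerate}
\end{lemma}

\begin{proof}
(1) After passing to $z$-extensions and twisting by an automorphic character, $\varphi$ is dual to a homomorphism $G'\to G$ with central kernel and normal image. An automorphic family $c$ is the system of Hecke eigenvalues of an automorphic form. After a right translation this form is nonzero at $1$. Its pullback to $G'(\mathbb A)$ is then a nonzero automorphic form with eigenvalues $\varphi(c)$ almost everywhere.

If $\cH$ is the endoscopic subgroup attached to $x$, then $\varphi(\cH)Z(\hat G')^0$ is an endoscopic subgroup attached to the image of $x$, and $\cH$ maps normally to it. The assertion about $\cE$ follows by induction.

(2) For automorphic families this is the independence of the $z$-pair. An endoscopic subgroup $\cH_1$ of $\cG_1$ has the form $\cH Z(\hat G_1)$, where $\cH=\cH_1\cap\cG$. The extension $\cH$ splits, because it contains an extension of $W$ by a maximal torus \cite{L79b,Raj}. The pair $\cH\subset\cH_1$ again satisfies the hypothesis of (2). Finally, a family in $\cH_1$ that is conjugate to one in $\cG$ lies in $\cH$. So induction applies.

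(3) Automorphic families correspond. The endoscopic subgroups of the Weil restriction are induced from those of ${}^LG_0$, so induction applies here too.
\end{proof}

\subsection{Review of the stabilization}
Let $\omega$ be the character attached to $\mathbf a$, assumed unitary. Fix a large finite set $V$ of places, an infinitesimal character $\nu$ at the archimedean places, and Satake classes $c=(c_v)_{v\notin V}$. Let $I_{\nu,c}$ be the corresponding summand of the discrete part of the trace formula for $(G\theta,\omega)$. It is a distribution on $G(k_V)\theta$. By \cite[X.8.1]{MW}, together with \cite{HD},
\begin{equation}\label{eq.stab}
I_{\nu,c}(f)=\sum_H\iota(H)\sum_{(\nu',c')\mapsto(\nu,c)}S^H_{\nu',c'}(f^H).
\end{equation}
Here $H$ runs over the finitely many classes of elliptic data that are unramified outside $V$, and $\iota(H)>0$. The stable distribution $S^H_{\nu',c'}$ lives on a $z$-extension $H_1$ and has a prescribed character on the kernel of $H_1\to H$. We use the following standard properties.

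\begin{itemize}
\item $I_{\nu,c}$ is a combination of twisted characters of automorphic representations with parameters $c$. Because $K$-spaces are used at real places, these may be representations of inner forms of $G$.
\item For $\theta=1$ and $\omega=1$, formula \eqref{eq.stab} holds for every inner form of $G$, and for the quasi-split form it defines $S^G_{\nu,c}$ inductively. In this case $I_{\nu,c}$ is the trace on the $(\nu,c)$-part of the discrete spectrum, plus terms induced from the discrete spectra of proper Levi subgroups.
\end{itemize}

\begin{lemma}\label{lem.support}
Let $G$ be quasi-split.
\begin{enumerate}
\item If $S^G_{\nu,c}\neq0$, then $c\in\cE({}^LG)$.
\item If $c$ is not imprimitive, then $S^G_{\nu,c}$ is the trace on the $(\nu,c)$-part of the discrete spectrum of $G$.
\item The Satake parameters of an automorphic representation of any inner form of $G$ lie in $\cE({}^LG)$.
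\end{enumerate}
\end{lemma}

\begin{proof}
Use induction on the number of roots, with $\theta=1$ and $\omega=1$ in \eqref{eq.stab}. If a Levi term or a term with $H\ne G$ is nonzero, then $c$ is imprimitive. This proves (2), and (1) follows.

For (3) we may assume that $c$ does not come from a proper Levi subgroup of the inner form. The representation is then cuspidal, and after a twist it occurs in the discrete spectrum. There are no Levi terms, so $I_{\nu,c}\ne0$ for a suitable $\nu$. Hence some $S^H_{\nu',c'}$ is nonzero, and (1) applies.
\end{proof}

\section{Positivity of transfers}\label{sec.3}

In this section $G$ is quasi-split, $\theta$ preserves a fixed $k$-splitting, and $\omega$ is unitary. Until subsection \ref{sub.nc} we work over a completion $F$ of $k$. Endoscopic data need not be elliptic, and all $z$-pairs are taken unitary.

\subsection{Review of $\Delta'_0$}\label{sub.D0}
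The splitting determines the transfer factor
\[
\Delta'_0=(\Delta_I^{\mathrm{new}}\Delta_{III})^{-1}\Delta_{II}\Delta_{IV}
\]
of \cite[5.5]{KS12}. It is a normalization of the factor used in \cite{MW}, where $\Delta_{IV}$ is absorbed into the orbital integrals.

Every maximal torus $T_H$ of $H$ has an admissible isomorphism $T_H\to T_\theta$, where $T$ is a $\theta$-admissible maximal $F$-torus of $G$ \cite[3.3]{KS}. Let $t\in T(F)$ be such that $\delta=t\theta$ is strongly regular, and let $\gamma_1\in H_1(F)$ lie over the image of $t$ in $T_H$. For this pair the cocycle $v(\sigma)$ of \cite[5.3]{KS} is trivial, so $\Delta_{III}$ reduces to a Langlands pairing. Therefore
\begin{equation}\label{eq.torus}
\Delta'_0(\gamma_1,\delta)=\langle\lambda(T,\theta),s_{T,\theta}\rangle^{-1}\,\eta(t,\gamma_1)\,\Delta_{II}(t)\,\Delta_{IV}(t).
\end{equation}
Here $\lambda(T,\theta)\in H^1(F,T_\ssc^\theta)$ is the twisted splitting invariant of \cite{KS12}, and $s_{T,\theta}$ is a $\Gamma$-invariant element of $(\hat T_\ad)_\theta$. The function $\eta$ is a character of the group of pairs $(t,\gamma_1)$.

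Suppose that the data and the pair are defined over $k$, and take global $a$-data and $\chi$-data. Then each of the four factors in \eqref{eq.torus} has product $1$ over all places. So $\prod_v\Delta'_{0,v}$ is the canonical adelic factor.

At a place outside $V$, each of the four factors equals $1$ on integral pairs with regular reduction. Thus $\Delta'_{0,v}$ is the unramified normalization there. It follows that the transfers in \eqref{eq.stab} are taken with respect to $\prod_{v\in V}\Delta'_{0,v}$.

\subsection{Comparison of two data on a common Levi subgroup}
A Levi subgroup $L$ of an endoscopic group $H$ is an endoscopic group for a Levi subspace $M\theta$ of $G\theta$. Every $L$ is relevant, by the existence of the tori $T$ above. Write $L_1$ for the preimage of $L$ in $H_1$.

Suppose that $L\subset H$ and $L'\subset H'$ give isomorphic data for conjugate Levi subspaces. An isomorphism of these data gives an $F$-isomorphism $L\simeq L'$, determined up to $L_\ad(F)$. It also gives a function $\mu$ on $(L_1\times_LL'_1)(F)$, namely the ratio of the two transfer factors. This function is a unitary character times a constant. Multiplication by $\mu$ identifies the test functions on $L_1(F)$ with those on $L_1'(F)$ \cite[I.2.5, I.2.6, I.3.3]{MW}.

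We call the resulting maps \emph{identifications}. The cases $H=H'$ and $L=H$ are included. Identifications compose, and they restrict to smaller Levi subgroups. Up to conjugation by $L(F)$, there are finitely many of them between a given $L$ and $L'$.

We will use the description of the image of transfer in \cite[I.4.11]{MW}, and its $K$-finite archimedean version in \cite[IV.3]{MW}. It says that a collection of test functions $\phi_H$, one for each datum, is the collection of transfers of a single $f$ provided that the stable orbital integrals of the constant terms $(\phi_H)_L$ correspond under all identifications.

\begin{lemma}\label{lem.sign}
If $\Delta'_0$ is used for all data, then $\mu(1)=1$. Thus $\mu$ is a character.
\end{lemma}

\begin{proof}
Take the two Levi subspaces to be standard. A conjugation between them can be effected by an element of $G_\ssc^\theta(F)$. Such an element fixes $\theta$ and is killed by $\omega$, so it does not change transfer factors. We may therefore assume that $L$ and $L'$ belong to the same $M\theta$.

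Choose a $\theta$-admissible torus $T\subset M$ and admissible isomorphisms $T_L\to T_\theta\leftarrow T_{L'}$ compatible with $L\simeq L'$. Use the same $a$-data and $\chi$-data for $H$ and $H'$, with trivial $\chi$-data on asymmetric orbits.

The two data for $M\theta$ are isomorphic. Hence $z=s'_{T,\theta}s_{T,\theta}^{-1}$ lies in the image of $Z(\hat M)$ in $(\hat T_\ad)_\theta$. This image is a torus. Its character group has a $\Gamma$-stable basis, indexed by the $\theta$-orbits of simple roots outside $M$. Its group of $\Gamma$-invariants is therefore connected, and $z$ pairs trivially with $H^1(F,T^\theta_\ssc)$. So the first factor in \eqref{eq.torus} is the same for $H$ and $H'$.

For a root $\alpha$ of $M$, the sum of the $\theta$-orbit of $\alpha^\vee$ is trivial on $z$. So a restricted root of $M$ comes from $H$ if and only if it comes from $H'$. The restricted roots outside $M$ lie in asymmetric orbits and contribute nothing to $\Delta_{II}$. Hence the two factors $\Delta_{II}$ agree. The factors $\Delta_{IV}$ play no role, since they are absorbed into the orbital integrals.

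We conclude that on the pairs coming from $T(F)$ the function $\mu$ is the quotient of the characters $\eta'$ and $\eta$. Letting the pair tend to $1$ gives $\mu(1)=1$.
\end{proof}

\subsection{Discrete pairs}
All representations of $H_1(F)$ and $L_1(F)$ are assumed to have the prescribed character on the kernel of $H_1\to H$. A \emph{discrete pair} for $H$ consists of a Levi subgroup $L$ and an irreducible essentially square-integrable representation $\sigma$ of $L_1(F)$, taken up to conjugacy.

By the Langlands classification and \cite{A93}, the space of virtual characters of $H_1(F)$ has a basis consisting of two kinds of elements:
\begin{itemize}
\item the characters $\Ind\sigma$ attached to discrete pairs;
\item the characters induced from unramified twists of elliptic tempered characters that are not discrete series.
\end{itemize}
Let $b(\pi;L,\sigma)$ be the coefficient of $\Ind\sigma$ in an irreducible representation $\pi$.

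Fix an inner product on $X^*(T_\theta)\otimes\mathbb R$ that is invariant under $\Gamma$ and the Weyl group. Let $|\sigma|$ be the length of the real part of the central character of $\sigma$. Let $|\pi|$ be the length of the real exponent in the Langlands data of $\pi$. We need two facts.
\begin{enumerate}
\item[(P1)] If $F$ is $p$-adic and $b(\pi;L,\sigma)\ne0$, then $\pi$ and $\sigma$ have the same cuspidal support.
\item[(P2)] If $b(\pi;L,\sigma)\ne0$, then $|\sigma|\le|\pi|$. If moreover $|\sigma|=|\pi|$, then $b(\pi;L,\sigma)>0$. Every $\pi$ has a pair of the latter kind.
\end{enumerate}
The first holds because the constituents of each basis element share one cuspidal support. For the second, $\pi$ is the sum of its own standard module and a combination of standard modules with strictly shorter exponents \cite{BW}. A tempered representation lies in $\Ind\sigma$ for a unique discrete pair, and corresponds to a representation $\rho$ of the $R$-group. By \cite{A93} its coefficient at that pair is $\dim\rho/|R|$, and its coefficient at any other pair is $0$.

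By Lemma \ref{lem.sign}, an identification carries the character of $\sigma$ to the character of a representation $\sigma'$, with no scalar factor. It preserves $|\sigma|$ and the span of the basis elements of the second kind. Identifications thus define an equivalence relation on the discrete pairs of all the data. Each class $x$ contains finitely many pairs for a given $H$. Let $b(\pi,x)$ be the sum of the coefficients of $\pi$ at those pairs. Two classes are \emph{inertially equivalent} if they have representatives that differ by an unramified twist.

\begin{lemma}\label{lem.PW}
Let $x$ be a class, $X$ its inertial class, and $Y$ a finite set of classes not containing $x$. There are a test function $f$ on $G(F)\theta$ and a function $\Phi$ on $X$ with the following properties. We have $\Phi(x)=1$ and $\Phi=0$ on $X\cap Y$. For every datum $H$, the function $f$ has a transfer $\phi_H$ such that
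\[
\tr\pi(\phi_H)=\sum_{y\in X}\Phi(y)\,b(\pi,y)
\]
for all irreducible $\pi$.
\end{lemma}

\begin{proof}
The set $X$ is the quotient of a complex torus by a finite group of affine transformations. When $F$ is archimedean the torus is replaced by a vector space. Interpolating and then averaging over the finite group, we obtain a Paley--Wiener function $\Phi$ on $X$ with the required values. Extend it by $0$.

For each $H$, the trace Paley--Wiener theorem \cite{BDK,CD} gives a function $\phi_H$ with the following traces. Its trace on $\Ind\sigma$ is the value of $\Phi$ at the class of $(L,\sigma)$, and its trace on each basis element of the second kind is $0$. The constant term $(\phi_H)_L$ has the same description on $L$. Since traces determine orbital integrals, these constant terms correspond under all identifications. So the $\phi_H$ are transfers of a single $f$.
\end{proof}

\subsection{Absence of cancellation}\label{sub.nc}
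We return to the number field and use the factor $\prod_{v\in V}\Delta'_{0,v}$.

\begin{proposition}\label{prop.nc}
Let $H$ run over a finite set of global endoscopic data. For each $H$ let
\[
D_H=\sum_\pi m(H,\pi)\tr\pi,\qquad m(H,\pi)\ge0,
\]
be a stable distribution on $H_1(k_V)$, the sum being over irreducible representations. Assume that, for each compact open subgroup at the finite places, only finitely many $\pi$ with $m(H,\pi)>0$ have nonzero fixed vectors. If $\sum_HD_H(f^H)=0$ for all $f$, then every $m(H,\pi)$ is $0$.
\end{proposition}

\begin{proof}
Let $\cP$ be the set of $(H,\pi)$ with $m(H,\pi)>0$, and suppose that it is not empty. Call two members of $\cP$ \emph{linked} if, at each finite $v\in V$, their cuspidal supports are equivalent as discrete pairs. This is an equivalence relation. Each class involves finitely many Bernstein components, so it is finite by our assumption.

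Fix a linkage class $\cP_0$, and choose $(H,\pi)\in\cP_0$ for which $\sum_{v\in V}|\pi_v|^2$ is maximal. By (P2) there is for each $v$ a class $x_v$ with $|x_v|=|\pi_v|$ and $b(\pi_v,x_v)>0$. Let $X_v$ be its inertial class.

Let $\cP_1$ be the set of $(H',\pi')\in\cP$ such that, for every $v$, the function $b(\pi'_v,\cdot)$ is nonzero somewhere on $X_v$. By (P1) this set involves finitely many Bernstein components, so it too is finite. Let $Y_v$ be the finite set of classes $y\ne x_v$ such that $b(\pi'_v,y)\neq0$ for some member of $\cP_1$.

Choose $f_v$ by Lemma \ref{lem.PW}, and put $f=\prod_vf_v$. Since the $D_H$ are stable, the hypothesis gives
\begin{equation}\label{eq.sum}
\sum_{(H',\pi')\in\cP_1}m(H',\pi')\prod_{v\in V}b(\pi'_v,x_v)=0.
\end{equation}

Consider a nonzero term. By (P1), and because identifications restrict to smaller Levi subgroups, $(H',\pi')$ is linked to $(H,\pi)$. By (P2) we have $|\pi'_v|\ge|x_v|=|\pi_v|$ for all $v$. Maximality forces equality at every $v$, and then (P2) shows that the term is positive. The term indexed by $(H,\pi)$ is nonzero, which contradicts \eqref{eq.sum}.
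\end{proof}

\section{The transfer theorem}\label{sec.4}

\subsection{Statement and first reduction}
In view of Lemmas \ref{lem.formal} and \ref{lem.support}(3), Theorem \ref{thm.A} is a consequence of the following statement.

\begin{theorem}\label{thm.main}
Let $\cH$ be a twisted endoscopic subgroup of an $L$-extension $\cG$. Then the inclusion maps $\cE(\cH)$ into $\cE(\cG)$.
\end{theorem}

We prove this by induction on the number of roots of $\hat G$, for all $\tau$ at once. Write $\bar H$ for the image of $\hat H$ in $\hat G_\ad$.

\begin{lemma}\label{lem.center}
If the center of $\bar H$ is nontrivial, then it contains a nontrivial element fixed by $\cH$.
\end{lemma}

\begin{proof}
Write $\hat G_\ad=\prod_O\hat G_O$, where $O$ runs over the orbits of $\tau$ on the set of simple factors. Let $n_O$ be the order of $\tau$ in $\Out(\hat G_O)$. On $\hat G_O$ we have $\tau^{n_O}=\Int(x_O)$ for a unique $x_O\in\hat G_O$.

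Put $x=(x_O)$. Every automorphism of $\hat G_\ad$ that commutes with $\tau$ fixes $x$. In particular $\cH$ fixes it. We may write $\tau=\Int(t)\circ\hat\theta$ on $\hat G_\ad$, where $\hat\theta$ preserves a splitting and $t$ lies in the torus $\hat T_\ad^{\hat\theta}\subset\bar H$. Then $x_O=t_O^{n_O}$, so $x\in\bar H$. Thus $x$ is central in $\bar H$.

It remains to see that $\bar H$ has trivial center when $x=1$. Let $O$ consist of $r$ factors. The group $\hat G_O^\tau$ is isomorphic to the group of fixed points of $\tau^r$ on one of them. When $x_O=1$, the order of $\tau^r$ on that factor equals its order as an outer automorphism. The assertion now follows from the appendix.
\end{proof}

\begin{lemma}\label{lem.red}
Assume Theorem \ref{thm.main} for groups with fewer roots than $\hat G$. Let $c'\in\cE(\cH)$ have image $c$ in $\cG$. If $\bar H$ has nontrivial center, or if $c'$ is imprimitive, then $c\in\cE(\cG)$.
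\end{lemma}

\begin{proof}
If $\bar H$ has nontrivial center, put $\cH_2=\cH$ and take $x$ as in Lemma \ref{lem.center}. Otherwise $\bar H=\hat H_\ad$, and $c'$ comes from $\cE(\cH_2)$ for an endoscopic subgroup $\cH_2\subset\cH$ defined by some $x\ne1$ in $\bar H$.

In both cases $x$ is a nontrivial semisimple element of $\hat G_\ad$, fixed by $\tau$ and by $\cH_2$, and its connected centralizer in $\hat H$ is $\hat H_2$. Let $\hat G_x$ be its connected centralizer in $\hat G$, and put $\cG_x=\hat G_x\cH_2$. This is a proper endoscopic subgroup of $\cG$, and it is stable under $\tau$.

The element $x$ lies in a maximal torus of $\bar H$. So $\tau$ preserves a Borel pair of $\hat G_x$, and it has finite order on the maximal torus of that pair. Moreover $(\hat G_x^\tau)^0=\hat H_2$. Thus $\cH_2$ is a twisted endoscopic subgroup of $\cG_x$. By induction $\cE(\cH_2)$ maps into $\cE(\cG_x)$, so $c$ is imprimitive.
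\end{proof}

\subsection{End of the proof}
Let $c'\in\cE(\cH)$, and suppose that its image $c$ does not lie in $\cE(\cG)$. By Lemma \ref{lem.red}, the group $\bar H$ has trivial center and $c'$ is not imprimitive. So $\cH$ is elliptic and $c'$ is automorphic, indeed cuspidal.

We first arrange that $\cG$ is an $L$-group. The automorphism $\tau$ determines an automorphism $\theta$ of $G$ that preserves a splitting and has finite order $N$. Choose a $z$-extension $p:G'\to G$, and let $G_1$ be the fiber product of the $N$ maps $\theta^i\circ p$. This is a $z$-extension, and $\theta$ lifts to it by cyclic permutation.

The automorphism $\tau$ then extends to $\cG_1=\cG Z(\hat G_1)\simeq{}^LG_1$. The group $\cH$ maps normally to the twisted endoscopic subgroup $\cH\cdot(Z(\hat G_1)^\tau)^0$. By Lemma \ref{lem.formal} we may replace $\cG$ by $\cG_1$. So we assume that $\cG={}^LG$, and that $\cH$ comes from elliptic data for some $(G,\theta,\mathbf a)$.

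Twisting by central cocycles affects neither hypothesis nor conclusion. Changing the isomorphism $\cG\simeq{}^LG$ by such a cocycle, we may assume that $\cH$ has a section with bounded projection to $\hat G$. Then $\omega$ is unitary. After twisting $c'$ by a cocycle in $(Z(\hat H)^\Gamma)^0\subset Z(\hat G)$, we may also assume that $c'$ belongs to a representation $\pi_0$ in the discrete spectrum of $H_1$, with the central normalization used in \eqref{eq.stab}.

Choose $V$ so that the data and $\pi_0$ are unramified outside $V$. Let $\nu$ be the image of the infinitesimal character of $\pi_0$, and apply \eqref{eq.stab} to $(\nu,c)$.

The left side vanishes. Otherwise $c$ would be automorphic on an inner form of $G$, and would lie in $\cE(\cG)$ by Lemma \ref{lem.support}(3).

On the right side, consider any datum $H'$ and any family $c''$ in $\cH'$ that maps to $c$. Lemma \ref{lem.red}, applied to $\cH'$, shows that $c''$ is not imprimitive. By Lemmas \ref{lem.formal}(2) and \ref{lem.support}(2), the distribution $S^{H'}_{\nu',c''}$ is therefore the trace on a part of the discrete spectrum of $H'_1$.

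It follows that
\[
D_{H'}=\iota(H')\sum_{(\nu',c'')\mapsto(\nu,c)}S^{H'}_{\nu',c''}
\]
is a stable combination of irreducible characters with nonnegative coefficients. Only finitely many $\nu'$ occur. So Harish-Chandra's finiteness theorem for automorphic forms gives the finiteness required in Proposition \ref{prop.nc}.

We have $\sum_{H'}D_{H'}(f^{H'})=0$ for all $f$, and therefore every $D_{H'}$ vanishes. But $\pi_0$ contributes a positive coefficient to $D_H$. This contradiction proves Theorem \ref{thm.main}.\qed

\subsection{Base change}
A family $c$ in $\cG$ restricts to a family $c_K$ in $\cG_K$. Its class at a place $w\mid v$ is $c_v^{[K_w:k_v]}$.

\begin{corollary}\label{cor.bc}
Let $K/k$ be a tower of cyclic extensions, for instance a solvable Galois extension. If $c\in\cE(\cG)$, then $c_K\in\cE(\cG_K)$.
\end{corollary}

\begin{proof}
We may assume that $K/k$ is cyclic and, by Lemma \ref{lem.formal}(2), that $\cG={}^LG$. The diagonal copy of ${}^LG$ in ${}^L\Res_{K/k}G$ is a twisted endoscopic subgroup for the cyclic permutation of the factors. Apply Theorem \ref{thm.main} and Lemma \ref{lem.formal}(3).
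\end{proof}

\section{Euler products}\label{sec.5}

\subsection{Review of a theorem of Langlands}
For a family $c$ and a finite dimensional representation $r$ of the $L$-extension, put
\[
L(s,c,r)=\prod_{v\notin S}\det(1-r(c_v)q_v^{-s})^{-1}.
\]
If $c$ comes from an automorphic family, the product converges in a right half-plane. Whether it continues meromorphically does not depend on the finite set $S$. It is multiplicative in $r$, and it is compatible with induction from $W_K$ to $W_k$.

Let $\cM\subset\cG$ be $L$-extensions, and let $\lambda$ be a cocharacter of $\hat G$ that is fixed by $\cM$ and has centralizer $\hat M$. It gives a grading $\g=\bigoplus_j\g_j$ of the Lie algebra of $\hat G$. We say that the representation of $\cM$ on $\g_1$ is \emph{of Langlands type}.

Langlands \cite{L71} proved that $L(s,c,\g_j)$ is meromorphic for $j\ge1$ when $M$ is a maximal Levi subgroup, $\g_j$ is the $j$th graded piece of the dual nilradical, and $c$ is cuspidal. See \cite{Sha} for quasi-split groups. This part of the theory uses only the constant terms of Eisenstein series, and it does not require genericity.

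The result extends to cuspidal $c$ and any representation of Langlands type. Indeed, $\g_1$ is a sum of weight spaces $\g_\beta$ for the torus $(Z(\hat M)^\Gamma)^0$. The connected centralizer of $\ker\beta$ has Lie algebra $\bigoplus_j\g_{j\beta}$, and in this group $M$ is a maximal Levi subgroup.

\subsection{Continuation for the families in $\cE(\cM)$}

\begin{theorem}\label{thm.L}
Let $r$ be a representation of $\cM$ of Langlands type, and let $c\in\cE(\cM)$. Then $L(s,c,r)$ continues meromorphically to $\mathbb C$.
\end{theorem}

\begin{proof}
We use induction on the number of roots of $\hat M$, over all number fields at once.

The space $\g_1$ is the sum of its intersections with the simple factors of $\g$. Consider one Galois orbit of factors. The projection onto it is normal on $\cM$ and takes values in the $L$-group of a Weil restriction. By parts (1) and (3) of Lemma \ref{lem.formal} we may therefore assume, after changing the ground field, that $\hat G$ is simple and adjoint. This does not increase the number of roots of $\hat M$.

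If $c$ is cuspidal, we are done by Langlands's theorem. Otherwise $c$ is the image of some $c'\in\cE(\cH)$, where $\cH$ is a proper endoscopic subgroup of $\cM$. If $\hat H$ is a torus, then $c'$ comes from a homomorphism $W\to\cH$. The Euler product is then the $L$-function of a representation of $W$, and it is meromorphic \cite{Tate}. So we assume that $\hat H$ is not a torus.

Decompose $\g_1$ into weight spaces $\g_\alpha$ for $Z(\hat M)$. It is enough to treat the sum over one Galois orbit of weights. This sum is induced from the representation $\g_\alpha$ of $\cM_K$, where $K$ is the field of definition of $\alpha$.

We claim that $K/k$ is cyclic. The group $\Gamma$ acts on $Z(\hat M)$ through diagram automorphisms, so the claim is clear unless $\hat G$ has type $D_4$ and the image of $\Gamma$ is $S_3$. In that case $\hat M$ has type $A_1^3$, since it is a proper $\Gamma$-stable Levi subgroup and has a proper endoscopic subgroup that is not a torus. Then $\Gamma$ acts trivially on $Z(\hat M)$, and $K=k$.

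Let $x\in\hat M$ lift the element of $\hat M_\ad$ that defines $\cH$. For $h\in\cH$ over $w\in W$ we have
\[
hxh^{-1}=b(w)x,\qquad b(w)\in Z(\hat M).
\]
The function $\chi=\alpha\circ b$ is a character of $W_K$. The group $\cH_K$ permutes the eigenspaces of $x$ in $\g_\alpha$, multiplying the eigenvalues by the values of $\chi^{-1}$. There are finitely many eigenvalues, so $\chi$ has finite order. It defines a cyclic extension $K'/K$.

As a representation of $\cH_K$, the space $\g_\alpha$ is thus a direct sum of representations induced from $\cH_{K'}$. The inducing representations are eigenspaces
\[
U_z=\{X\in\g_\alpha:\Ad(x)X=zX\}.
\]
It remains to continue the Euler products $L(s,c'_{K'},U_z)$.

Consider
\[
\mathfrak u=\bigoplus_{j\in\mathbb Z}\{X\in\g_{j\alpha}:\Ad(x)X=z^jX\}.
\]
This is a reductive subalgebra of $\g$ of maximal rank, and $\cH_{K'}$ normalizes it. The cocharacter $\lambda$ has weight $j$ on the $j$th summand. The summand of degree $0$ is the Lie algebra of $\hat H$, and the summand of degree $1$ is $U_z$. Hence $U_z$ is a representation of $\cH_{K'}$ of Langlands type.

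By Corollary \ref{cor.bc} we have $c'_{K'}\in\cE(\cH_{K'})$. Since $\hat H$ has fewer roots than $\hat M$, the induction hypothesis applies.
\end{proof}

\begin{corollary}\label{cor.L}
Let $r$ be a representation of $\cM$ of Langlands type. Let ${}^LH\to\cM$ be a composite of normal homomorphisms and inclusions of twisted endoscopic subgroups. Then $L^S(s,\pi,r)$ is meromorphic for every automorphic representation $\pi$ of every inner form of $H$.
\end{corollary}

\begin{proof}
By Lemma \ref{lem.support}(3), Lemma \ref{lem.formal}(1) and Theorem \ref{thm.main}, the image of the Satake parameters of $\pi$ lies in $\cE(\cM)$. Apply Theorem \ref{thm.L}.
\end{proof}

\subsection{Proof of Theorem \ref{thm.B}}
We use five gradings of the adjoint exceptional groups, each attached to a maximal Levi subgroup.
\[
\begin{array}{c|ccccc}
\hat G & E_6 & E_7 & E_8 & E_7 & E_8\\ \hline
\hat M & D_5 & D_6 & D_7 & E_6 & E_6\times A_1\\
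\g_1 & 16 & 32 & 64 & 27 & 27\otimes2
\end{array}
\]
In each case $\hat M$ acts faithfully on $\g_1$, and its image contains the scalars. In the first three cases $\g_1$ is a half-spin representation. So for $n=4,5,6$, a half-spin representation of $GSpin(2n+2,\mathbb C)$ is the pullback of $\g_1$ by a normal homomorphism. The same holds for the representation $27$ of the simply connected group $E_6(\mathbb C)$, and for the representation $27\otimes2$ of $E_6(\mathbb C)\times GL(2,\mathbb C)$.

For (1) and (2), let $n=a+b$ with $b\ge0$. Write the quadratic space of dimension $2n+2$ as an orthogonal sum of spaces of dimensions $2a+1$ and $2b+1$. Let $\tau$ be conjugation, in the Clifford group, by the product of an orthonormal basis of the first summand. It is an involution of $GSpin(2n+2,\mathbb C)$.

The identity component of its group of fixed points is the image of
\[
GSpin(2a+1,\mathbb C)\times GSpin(2b+1,\mathbb C),
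\]
which is the dual group of $GSp(2a)\times GSp(2b)$. A half-spin representation restricts to the tensor product of the two spin representations. Corollary \ref{cor.L} now gives (2). The case $b=0$ gives (1).

For (3), the group $F_4(\mathbb C)$ is the group of fixed points of the involution of $E_6(\mathbb C)$ that preserves a splitting, and $27$ restricts to $26\oplus1$. Corollary \ref{cor.L} continues the products
\[
L^S(s,\pi,26)\,\zeta_k^S(s)\qquad\text{and}\qquad L^S(s,\pi\times\pi',26\otimes2)\,L^S(s,\pi'),
\]
where $\pi'$ is an automorphic representation of $GL(2)$. The second factor of each product is meromorphic and nonzero, so we may divide by it.

For (4), let $K/k$ be the quadratic extension that splits the quasi-split form, and let $c$ be the family of Satake parameters of $\pi$. The $L$-function in question is $L(s,c_K,27)$. By Lemma \ref{lem.support}(3) and Corollary \ref{cor.bc} we have $c_K\in\cE(E_6(\mathbb C)\times W_K)$. Lemma \ref{lem.formal}(1) and Theorem \ref{thm.L} complete the proof.\qed

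\appendix
\section{Automorphisms of minimal order}

\subsection{Fixed points in the adjoint group}
Let $\hat G$ be simple and adjoint. Let $\tau$ be an automorphism whose order $e$ equals its order in $\Out(\hat G)$. In Lemma \ref{lem.center} we used the fact that $(\hat G^\tau)^0$ has trivial center.

This is clear when $e=1$. For $e=2$ and $e=3$ the fixed subalgebras are classified in \cite[Chapter 8]{Kac}. The list is as follows.
\[
\begin{array}{c|c|l}
\g & e & \g^\tau\\ \hline
\mathfrak{sl}_n\ (n\ge3) & 2 & \mathfrak{so}_n,\ \text{or }\mathfrak{sp}_n\text{ with $n$ even}\\
\mathfrak{so}_{2n}\ (n\ge4) & 2 & \mathfrak{so}_a\oplus\mathfrak{so}_b,\ \text{with $a,b$ odd and }a+b=2n\\
\mathfrak e_6 & 2 & \mathfrak f_4\ \text{or}\ \mathfrak{sp}_8\\
\mathfrak{so}_8 & 3 & \mathfrak g_2\ \text{or}\ \mathfrak{sl}_3
\end{array}
\]
In each case $\g^\tau$ is semisimple. So it is enough to check that the center of a group with Lie algebra $\g^\tau$, acting on $\g$, acts trivially.

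In the first row the centers of $SO(n)$ and $Sp(n)$ consist of scalar matrices. The groups $SO(a)\times SO(b)$, $F_4$ and $G_2$ have trivial center. Under $Sp(8)$ we have $\mathfrak e_6=\mathfrak{sp}_8\oplus U$, where $U$ has dimension $42$ and lies in $\Lambda^4\mathbb C^8$, so $-1$ acts trivially. Under $SL(3)$ we have
\[
\mathfrak{so}_8=\mathfrak{sl}_3\oplus\mathrm{Sym}^3\mathbb C^3\oplus(\mathrm{Sym}^3\mathbb C^3)^*,
\]
so the cube roots of unity act trivially.

\end{document}
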